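\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\inn}{\mathsf{i}}
\newcommand{\out}{\mathsf{o}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Continuous symmetry in 2D lattice models:\\ measurable interactions and hard cores}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
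We prove that continuous symmetries of 2D lattice systems are unbroken, with
power law decay of correlations, for every bounded measurable interaction of
finite range. For nearest neighbour interactions on a homogeneous space it is
enough that the one-site conditional distributions be defined. We also treat
equilibrium states with arbitrary nearest neighbour hard cores, recurrent
long-range couplings, and random surfaces with measurable potentials.
\end{abstract}

\section{Introduction and results}

\subsection{The regularity problem: an overview}

This paper concerns classical spin systems on $\Z^2$ which are symmetric under a
compact connected Lie group $G$. The spins take values in a standard Borel space
$S$, on which $G$ acts measurably, preserving a probability measure $\lambda$.
The formal Hamiltonian is
\begin{equation}\label{H}
\mathcal H(\phi)=\sum_X U_X(\phi_X).
\end{equation}
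The sets $X$, called \emph{bonds}, are the translates of finitely many finite
subsets of $\Z^2$. The functions $U_X:S^X\to(-\infty,+\infty]$ are measurable and
translation invariant, and $U_X(g\phi_X)=U_X(\phi_X)$ for $g\in G$. We write
$w_X=e^{-U_X}$. Distances are measured in the supremum norm $|\cdot|$, the integer
$R\ge1$ bounds the diameters of the bonds, and $\Lambda_n=\{x:|x|\le n\}$. For
finite $V$ put
\[
z_V(\phi)=\int\prod_{X\cap V\ne\emptyset}w_X(\phi_X)\,\lambda^V(d\phi_V),\qquad
\pi_V(\phi)=\frac1{z_V(\phi)}\prod_{X\cap V\ne\emptyset}w_X(\phi_X).
\]
The law $\mu$ of a field, defined on a set of sites containing $\Lambda_{n+R}$, is
\emph{Gibbs in $\Lambda_n$} if almost surely $0<z_{\Lambda_n}<\infty$ and
$\pi_{\Lambda_n}$ is the conditional density of $\phi_{\Lambda_n}$ given the other
spins. A \emph{Gibbs state} is a law on $S^{\Z^2}$ which is Gibbs in every
$\Lambda_n$.

Mermin and Wagner \cite{MW,M} showed that the Heisenberg model has no spontaneous
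magnetization in two dimensions. For smooth interactions, invariance of all Gibbs
states is due to Dobrushin and Shlosman \cite{DS}, power law bounds to McBryan and
Spencer \cite{MS} and Shlosman \cite{S}, and the long-range theory to
\cite{P,FP,BPK}. Ioffe, Shlosman and Velenik \cite{ISV} replaced smoothness by
continuity, and allowed some integrable singularities. Gagnebin and Velenik
\cite{GV} extended the power law to continuous long-range interactions. Hard cores
were handled by Richthammer \cite{R} for point processes, and by Mi\l o\'s and
Peled \cite{MP} for random surfaces whose potential is smooth where it is finite.
See \cite{PS} for a survey.

All of these arguments use some regularity. In \cite{ISV} the interaction is
written as $U_0-\upsilon$, with $U_0$ smooth and $\upsilon\ge0$ small in an
integral sense. This is not always possible. Take $S=G=\Sone$ and the nearest
neighbour interaction
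\begin{equation}\label{cantor}
U(\phi_x,\phi_y)=-\beta\,\one_N(\phi_x-\phi_y),
\end{equation}
where $N=-N$ is compact, nowhere dense and of positive measure. Every continuous
majorant of $U$ is nonnegative, so $\upsilon\ge\beta\one_N$, which is not small at
low temperature.

\subsection{No symmetry breaking for measurable interactions}

Our main result is that no regularity is needed. It is expressed by the following
estimate: for $1\le k\le n$, $g\in G$ and measurable $f$ with $|f|\le1$,
\begin{equation}\label{main}
\Bigl|\mu\bigl[f(g\phi_{\Lambda_k},\phi_{\Lambda_n^c})\bigr]-
\mu\bigl[f(\phi_{\Lambda_k},\phi_{\Lambda_n^c})\bigr]\Bigr|
\le C\Bigl(\frac kn\Bigr)^{c}.
\end{equation}

\begin{theorem}\label{T1}
Suppose that one of the following holds:
\begin{itemize}
\item[(i)] the interaction (\ref{H}) is bounded;
\item[(ii)] $S$ is a homogeneous space of $G$, the interaction is nearest
neighbour, given by a symmetric function $U$, and
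\begin{equation}\label{adm}
0<\int\prod_{i=1}^4e^{-U(a,b_i)}\lambda(da)<\infty\qquad
\text{for all }b_1,\dots,b_4\in S.
\end{equation}
\end{itemize}
Then there are $C<\infty$ and $c>0$ such that (\ref{main}) holds for every $n$ and
every $\mu$ which is Gibbs in $\Lambda_n$. In particular, all Gibbs states are
$G$-invariant.

In case (i), moreover, the density $p_n(\cdot|\bar\phi)$ of $\phi_V$,
$V\subset\Lambda_n$, under the Gibbs distribution in $\Lambda_n$ with boundary
condition $\bar\phi$ satisfies
\begin{equation}\label{ratio}
\Bigl|\frac{p_n(ga|\bar\phi)}{p_n(a|\bar\phi)}-1\Bigr|\le C_V\,n^{-c}
\qquad\text{for all }a,\ g,\ \bar\phi .
\end{equation}
\end{theorem}

Case (i) covers (\ref{cantor}). Integrating (\ref{ratio}) gives the bound on
conditional probabilities in Theorem 1 of \cite{ISV}. For homogeneous $S$ it also
shows that the joint law of $\phi_x,\phi_y$ has a density within $C|x-y|^{-c}$ of
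$1$, so the singular component allowed there is absent.

Condition (\ref{adm}) says only that the conditional distribution of one spin is
defined for all values of its neighbours. On the circle it holds for the singular
interactions of \cite{ISV}, and for every $U$ which is bounded below and is
infinite on less than a quarter of the circle.

For $G=SO(d)$ acting on the unit sphere of $\R^d$, averaging (\ref{main}) over $g$
gives $|\mu[\phi_x\cdot\phi_y]|\le C|x-y|^{-c}$. A power law is the best possible
general bound, because of the low temperature XY model \cite{FS}. Exponential decay
for the standard interaction with $d\ge3$ is the subject of the recent preprints
\cite{O,DHY}.

Theorem \ref{T1} follows from a criterion which does not refer to regularity. A
family of bonds is \emph{sparse} if its members are at mutual distances greater
than $R$. Then no bond meets two of them.

\begin{definition}
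The law $\mu$ is $(M,\varepsilon)$-tight in $\Lambda_n$ if
$\mu(\pi_X>M\text{ for all }X\in\cA)\le\varepsilon^{|\cA|}$ for every sparse
family $\cA$ of bonds in $\Lambda_n$.
\end{definition}

\begin{theorem}\label{Tcrit}
There is $\varepsilon_0>0$, depending only on the family of bonds, with the
following property. For every interaction (\ref{H}) and every $M$ there are
$C<\infty$ and $c>0$ such that (\ref{main}) holds whenever $\mu$ is Gibbs and
$(M,\varepsilon_0)$-tight in $\Lambda_n$.
\end{theorem}

In the proof we leave the interaction as it is and smooth the field, rotating each
spin by a small independent random angle. The noisy field has a differentiable
density. Its Fisher information along a spin-wave is a Dirichlet form, whose
conductances are covariances of the noise given the noisy field. A measurable
function is nearly constant near most points, and this makes these covariances
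decay exponentially.

Several ingredients are borrowed. Conditioning on the shapes of concentric layers
comes from \cite{DS}, and confining the irregularity to a subcritical percolation
from \cite{ISV}. Our percolation is the two-replica swapping of van den Berg
\cite{vdB} and Sheffield \cite{Sh}. The Fisher information enters through the
integration by parts behind the classical Bogoliubov inequality \cite{M,BLL}.
Conditioning on a noisy copy of a field is familiar from renormalization and
stochastic localization \cite{BBD}.

\subsection{Hard-core case}

When (\ref{adm}) fails, the boundary condition can freeze the system. Consider the
constrained XY model studied in \cite{A}:
\begin{equation}\label{PS}
U(\phi)=-\cos\phi\ \text{ for }|\phi|\le\alpha,\qquad U(\phi)=+\infty\
\text{ for }|\phi|>\alpha .
\end{equation}
For certain small $\alpha$, non-invariant states are built from frozen
configurations in \cite[Theorem 4]{ISV}. That paper asks whether the states with
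zero boundary condition are invariant.

Let $\T_L=(\Z/2L\Z)^2$, and let $\mu_n^{\rm f}$ be the Gibbs distribution in
$\Lambda_n$ with free boundary condition. An \emph{equilibrium state} is a
translation invariant Gibbs state which satisfies the variational principle: the
relative entropy of its restriction to $\Lambda_n$ with respect to
$\mu_n^{\rm f}$ is $o(n^2)$.

\begin{theorem}\label{Thard}
Suppose that the interaction is nearest neighbour, given by a symmetric function
$U$ which is bounded below and is not almost everywhere infinite. Then
(\ref{main}) holds, with constants depending only on the model, for each of the
following measures:
\begin{itemize}
\item[(a)] the Gibbs distribution on $\T_L$, $L\ge n+2$;
\item[(b)] every equilibrium state;
\item[(c)] the Gibbs distribution in any finite set containing $\Lambda_{n+1}$,
with free or constant boundary condition, provided that $G=SO(d)$, $d\ge2$, acts
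on the unit sphere and $U$ is a non-increasing function of $\phi_x\cdot\phi_y$.
\end{itemize}
\end{theorem}

Thus no equilibrium state breaks the symmetry, whatever the hard core. Part (c)
answers the question of \cite{ISV} affirmatively, for every $\alpha>0$. For small
$\alpha$ the model (\ref{PS}) lifts to a Lipschitz random surface, whose
delocalization is known from \cite{MP,CP}.

\subsection{Infinite range case}

Now let
\begin{equation}\label{HJ}
\mathcal H(\phi)=\sum_{\{x,y\}}J_{x-y}\,U(\phi_x,\phi_y),\qquad
J_x=J_{-x},\quad J_0=0,\quad\sum_x|J_x|=1 .
\end{equation}

\begin{theorem}\label{Tlong}
Suppose that
\begin{itemize}
\item the random walk with step distribution $|J|$ is recurrent;
\item the function $U$ is bounded, measurable, symmetric and $G$-invariant.
\end{itemize}
Then every Gibbs state of (\ref{HJ}) is $G$-invariant.
\end{theorem}

For continuous $U$ this is Theorem 2 of \cite{ISV}. Recurrence cannot be dropped,
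even for smooth $U$ \cite{BPK}.

\subsection{Non-compact symmetry group: delocalization}

The method also applies to $S=G=\R$. Let $\phi$ be the real field on $\T_L$,
$L\ge2$, with $\phi_0=0$ and density proportional to
$\exp\{-\sum U(\phi_x-\phi_y)\}$, the sum being over the edges.

\begin{theorem}\label{Tsurf}
Let $U:\R\to(-\infty,+\infty]$ be even, measurable and bounded below, with
$0<\int e^{-U}<\infty$. Then there are $C$ and $c>0$, depending only on $U$, such
that for all $v\in\T_L$ and $a\in\R$
\[
\Pb(a\le\phi_v\le a+1)\le\frac{C}{\sqrt{\log(2+|v|)}} .
\]
Consequently $\operatorname{Var}\phi_v\ge c\log|v|$ for $|v|\ge C$.
\end{theorem}

The Gaussian case shows that both orders are sharp. The hypotheses are those used
in \cite{MP} to define the model. The variance bound is proved there for
$|v|\gtrsim\log^2L$, when $U$ is $\mathcal C^2$ on an interval and infinite outside
it. For earlier results see \cite{BLL,ISV}, and for finer results under stronger
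hypotheses see \cite{BCS}.

\subsection{Symmetry breaking, and the limits of the results}

In view of Theorem \ref{T1}(ii), one might expect invariance whenever all
conditional distributions are defined. For general spin spaces this is false.

\begin{proposition}\label{Pex}
There is an everywhere finite, $\Sone$-invariant nearest neighbour interaction on
$S=\Sone\times\Z$, with $0<z_V(\phi)<\infty$ for all finite $V$ and all $\phi$,
which has a Gibbs state that is not $\Sone$-invariant.
\end{proposition}

We do not know whether the monotonicity in Theorem \ref{Thard}(c) is needed, and
we obtain no rate of decay in Theorem \ref{Tlong}.

\section{Proofs}

It is enough to treat $G=\Sone=\R/2\pi\Z$. Indeed, every element of the Lie
algebra of $G$ is tangent to a torus, so the algebra has a basis of vectors tangent
to circle subgroups. The product of these circles contains a neighbourhood of the
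identity. Since $G$ is compact and connected, every $g$ is a product of a bounded
number of elements of these circles, and (\ref{main}) can be applied to the
factors one at a time. We write the action of the circle as $\phi+t$, $t\in\R$.

If a torus acts on a probability space, preserving the measure, and $f$ is bounded
and measurable, then
\begin{equation}\label{cont}
\|f(\cdot+t)-f\|_1\to0\qquad\text{as }t\to0 .
\end{equation}
To see this, write the norm as the mean over $\phi$ of
$\int|f(\phi+u+t)-f(\phi+u)|\,du$ and use dominated convergence. This fact takes
the place of regularity.

\subsection{Theorem \ref{Tcrit}: a finite system with noise}\label{Snoise}

By a \emph{system} we mean a finite set of sites, each carrying a probability
space with a measure preserving action of $\Sone$, together with finitely many
bonds $X$ (repetitions allowed) and finite weights $w_X(\phi_X)\ge0$. Its law $\nu$
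has density $W=\mathrm{const}\cdot\prod_Xw_X$ with respect to the product measure.
The system is \emph{invariant} if $W(\phi+t\one)=W(\phi)$ for all $t$.

\subsubsection{The noisy field}

Fix $\delta\in(0,1]$. Let $\phi\sim\nu$, and let $\xi$ be an independent real field
with density $\rho(\xi)=\prod_x(2\delta)^{-1}e^{-|\xi_x|/\delta}$. The marginals of
$\rho$ are also denoted by $\rho$. The field $\theta=\phi+\xi$ has density
$p(\theta)=\int W(\theta-\xi)\rho(\xi)\,d\xi$. Given $\theta$, the noise has
density $W(\theta-\xi)\rho(\xi)/p(\theta)$. We denote the mean and covariance for
this conditional law by $\langle\cdot\rangle$ and $\langle\cdot\,;\cdot\rangle$.
Put
\[
s_x=-\delta^{-1}\operatorname{sgn}\xi_x,\qquad F_x=\langle s_x\rangle,\qquad
F_\tau=\sum_x\tau_xF_x\quad(\tau\text{ a real field}).
\]
Let $\partial_\tau$ be the derivative along $t\mapsto\theta+t\tau$, and
$\partial_x$ the derivative in the single coordinate $\theta_x$. A shift of
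$\theta$ can be moved onto the noise:
$p(\theta+u)=\int W(\theta-\xi)\rho(\xi+u)\,d\xi$. Since $\log\rho$ is Lipschitz,
we may differentiate under the integral. For bounded $f=f(\phi)$ we get
\begin{equation}\label{der}
\partial_\tau p=F_\tau\,p,\qquad
\partial_\tau\langle f\rangle=\sum_x\tau_x\langle f;s_x\rangle,\qquad
\partial_yF_x=\langle s_x;s_y\rangle\quad(y\ne x).
\end{equation}
The integral of $\Phi(\theta+t\tau)p(\theta+t\tau)$ does not depend on $t$. Hence,
if $\Phi$ and $\partial_\tau\Phi$ are bounded,
\begin{equation}\label{ibp}
\E\,\partial_\tau\Phi=-\E[\Phi F_\tau].
\end{equation}
In an invariant system $p(\theta+t\one)=p(\theta)$, and replacing $\theta$ by
$\theta+t\one$ rotates the conditional law of $\phi$ by $t$. Therefore
\begin{equation}\label{ward}
\sum_xF_x=0,\qquad
\sum_x\langle f;s_x\rangle=\frac d{dt}\Big|_{t=0}\langle f(\phi+t\one)\rangle .
\end{equation}

\subsubsection{Swap clusters}

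Given $\theta$, let $\xi'$ be a second, independent sample of the conditional law
of the noise, and let $\phi'=\theta-\xi'$. Then $(\phi',\xi')$ has the same law as
$(\phi,\xi)$. For $Y\subset X$ let $\xi^Y$ equal $\xi'$ on $Y$ and $\xi$ on
$X\setminus Y$, and set
\[
\Gamma_X^Y=w_X(\theta_X-\xi^Y)\,w_X(\theta_X-\xi^{X\setminus Y}),\qquad
\underline\Gamma_X=\min_{Y\subset X}\Gamma_X^Y,\qquad
\eta_X=1-\underline\Gamma_X/\Gamma_X^\emptyset ,
\]
with $\eta_X=0$ if $\Gamma_X^\emptyset=0$. Given $\theta,\xi,\xi'$, declare the
bonds \emph{open} independently, with probabilities $\eta_X$. An open bond joins
all its sites. We write $\lr$ for connection by open bonds, $\Pb$ for the joint law
of all these variables, and $\Pb_\theta$ for the law given $\theta$.

Given $\theta$ and the set $\mathcal O$ of open bonds, the density of $(\xi,\xi')$
is proportional to
\[
\rho(\xi)\rho(\xi')\prod_{X\notin\mathcal O}\underline\Gamma_X
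\prod_{X\in\mathcal O}\bigl(\Gamma_X^\emptyset-\underline\Gamma_X\bigr).
\]
The factor $\underline\Gamma_X$ is unchanged when $\xi$ and $\xi'$ are exchanged at
any set of sites, and $\Gamma_X^\emptyset$ is unchanged when they are exchanged on
all of $X$. So \emph{exchanging $\xi$ and $\xi'$ on a union of clusters preserves
this conditional law}.

\begin{lemma}\label{Lcov}
If $f$ and $h$ are bounded functions of $(\theta,\xi_Y)$ and of
$(\theta,\xi_{Y'})$ respectively, then
$|\langle f;h\rangle|\le2\|f\|_\infty\|h\|_\infty\,\Pb_\theta(Y\lr Y')$.
\end{lemma}

\begin{proof}
We have $\langle f;h\rangle=\E_\theta[f(\xi)(h(\xi)-h(\xi'))]$. If $Y$ is not
connected to $Y'$, the exchange on the clusters meeting $Y'$ reverses the sign of
the integrand. That event therefore contributes nothing.
\end{proof}

\begin{lemma}\label{Lfisher}
In an invariant system $\E F_\tau^2\le\delta^{-2}\cE(\tau)$, where
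\[
\cE(\tau)=\sum_{x,y}(\tau_x-\tau_y)^2\,\Pb(x\lr y).
\]
\end{lemma}

\begin{proof}
By (\ref{ward}) the symmetric matrix $\E[F_xF_y]$ has zero row sums, so
\[
\E F_\tau^2=-\frac12\sum_{x\ne y}(\tau_x-\tau_y)^2\,\E[F_xF_y].
\]
For $x\ne y$ we have $\E[s_xs_y]=0$, whence
$\E[F_xF_y]=-\E\langle s_x;s_y\rangle$. By Lemma \ref{Lcov} this is at most
$2\delta^{-2}\Pb(x\lr y)$ in absolute value.
\end{proof}

\subsubsection{Removing the noise}

\begin{proposition}\label{Pone}
Suppose that an invariant system has two sites $\inn,\out$ with spin space $\Sone$.
Let $q$ be the density of $\phi_\inn-\phi_\out$ with respect to the normalized Haar
measure. Then for every $\tau$
\[
\|q-1\|_1\le2\,\Pb(\inn\lr\out)+2\pi\delta^{-1}\Delta(\tau),
\]
where
\[
\Delta(\tau)=\cE(\tau)^{1/2}+2\sum_x\Bigl(|1-\tau_x|\,\Pb(x\lr\inn)+
|\tau_x|\,\Pb(x\lr\out)\Bigr).
\]
\end{proposition}

\begin{proof}
Take $h\in\mathcal C^1(\Sone)$, and put $H=h(\phi_\inn-\phi'_\out)$ and
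$\Phi(\theta)=\E_\theta H$. Differentiating as in (\ref{der}) gives one term for
each replica: $\partial_\tau\Phi=\sum_x\tau_x(a_x+b_x)$, where
\[
a_x=\E_\theta[H(s_x-F_x)],\qquad b_x=\E_\theta[H(s'_x-F_x)].
\]
After $\xi'$ is integrated out, $a_x$ is the covariance of $s_x$ with a function of
$\phi_\inn$ bounded by $\|h\|_\infty$. The same applies to $b_x$ and $\out$. By
Lemma \ref{Lcov},
\[
|a_x|\le2\delta^{-1}\|h\|_\infty\Pb_\theta(x\lr\inn),\qquad
|b_x|\le2\delta^{-1}\|h\|_\infty\Pb_\theta(x\lr\out).
\]
By (\ref{ward}),
\[
\E_\theta\,h'(\phi_\inn-\phi'_\out)=\sum_xa_x
=\partial_\tau\Phi+\sum_x\bigl((1-\tau_x)a_x-\tau_xb_x\bigr).
\]
Taking expectations and using (\ref{ibp}) and Lemma \ref{Lfisher}, we obtain
$|\E\,h'(\phi_\inn-\phi'_\out)|\le\delta^{-1}\|h\|_\infty\Delta(\tau)$.

A continuous $f$ with $|f|\le1$ differs from its mean by the derivative of some $h$
with $\|h\|_\infty\le2\pi$. Also, the exchange on the cluster of $\out$ shows that
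$\E f(\phi_\inn-\phi_\out)$ and $\E f(\phi_\inn-\phi'_\out)$ differ by at most
$2\Pb(\inn\lr\out)$. The supremum over $f$ gives the claim.
\end{proof}

\subsection{Theorem \ref{Tcrit}: the power law}

Let $D$ be the largest number of bonds within distance $R$ of a given bond, itself
included. Define $\varepsilon_0$ by
\begin{equation}\label{eps}
(2\varepsilon_0)^{1/(4D)}=\frac1{4D}.
\end{equation}
Increasing $M$ preserves tightness, so we assume $M\ge1/\varepsilon_0$. We shall
choose $\delta$, then an integer $K\ge8$, then an integer $r_*\ge4R$.

\subsubsection{Independent annuli}

Let $r_j=K^j\max(k,r_*)$, and let $m$ be the largest index with $r_m\le n$. We may
assume $m\ge1$, since otherwise (\ref{main}) holds for a large $C$. Define the
annuli $A_j=\Lambda_{r_{j+1}}\setminus\Lambda_{r_j+R}$, $0\le j<m$, and the layers
\[
Q_0=\Lambda_{r_0+R},\qquad Q_j=\Lambda_{r_j+R}\setminus\Lambda_{r_j}\quad(0<j<m),
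\qquad Q_m=\Lambda_{r_m}^c .
\]
A bond either lies in one layer, or meets exactly one annulus $A_j$ and lies in
$Q_j\cup A_j\cup Q_{j+1}$.

Let $\phi\sim\mu$. Take independent uniform angles $\beta_0,\dots,\beta_{m-1}$, put
$\beta_m=0$, and define $\omega$ on the layers by
$\omega_{Q_j}=\phi_{Q_j}-\beta_j$. The weights of bonds inside a layer depend on
$\omega$ only. So, given $\omega$, the angles and the spins in the annuli have
density proportional to $\prod_jW_j(\beta_j,\phi_{A_j},\beta_{j+1})$, where
\[
W_j(a,\phi_{A_j},b)=\prod_{X\cap A_j\ne\emptyset}
w_X\bigl(\omega_{Q_j}+a,\ \phi_{A_j},\ \omega_{Q_{j+1}}+b\bigr).
\]
Each $W_j$ is invariant under simultaneous rotation of its arguments. Hence the
variables $\zeta_j=(\beta_j-\beta_{j+1},\,\phi_{A_j}-\beta_{j+1})$ are independent
given $\omega$.

We regard $W_j$ as an invariant system on $A_j\cup\{\inn,\out\}$, in which the
layers $Q_j$ and $Q_{j+1}$ are collapsed to sites $\inn$ and $\out$ with spins $a$
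and $b$. Let $\nu_j$, $\Pb_j$, $q_j$ be the corresponding objects of Section
\ref{Snoise}. They depend on $\omega$. The law of
$(\phi_\inn-\phi_\out,\phi_{A_j}-\phi_\out)$ under $\nu_j$ is the conditional law
of $\zeta_j$.

Given $\omega$, the angle $\beta_0$ has density $q=q_0*\dots*q_{m-1}$, and $q-1$
is the convolution of the functions $q_j-1$. Since
$f(\phi_{\Lambda_k},\phi_{\Lambda_n^c})$ is a function of $\omega$ and $\beta_0$,
the left side of (\ref{main}) is at most
\begin{equation}\label{prod}
2\,\E\|q-1\|_1\le2\Bigl(\E\prod_{j<m}\|q_j-1\|_1^2\Bigr)^{1/2},
\end{equation}
where $\E$ is now the mean over $\omega$.

\subsubsection{Open bonds are rare}

For a family $\cA$ of bonds put
$\Psi_\cA=\prod_{X\in\cA}(\varepsilon_0+\one_{\pi_X>M})$.

\begin{lemma}\label{Lrare}
There is $\delta$, depending only on $M$ and the model, such that for all $\omega$,
all $j$ and every nonempty sparse family $\cB$ of bonds in $A_j$
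\[
\Pb_j(\text{all bonds of }\cB\text{ are open})\le
2\sum_{\cA\subset\cB,\ |\cA|=\lceil|\cB|/4\rceil}\nu_j[\Psi_\cA].
\]
\end{lemma}

\begin{proof}
Let $\epsilon_X(\delta)$ be the mean of $\eta_X$ when $\theta_X,\xi_X,\xi'_X$ are
independent, with laws $\lambda^X,\rho,\rho$. We claim that
$\epsilon_X(\delta)\to0$ as $\delta\to0$. Apply (\ref{cont}) to $\arctan w_X$ and
to $\one_{w_X=0}$. With probability tending to one, either all the numbers
$w_X(\theta_X-\xi^Y)$, $Y\subset X$, vanish, or their ratios to $w_X(\theta_X)>0$
are all close to $1$. In both cases $\eta_X$ is small, which proves the claim.
There are finitely many bonds up to translation, so we can fix $\delta$ with
$M^3\epsilon_X(\delta)\le\varepsilon_0$ for all $X$.

For $X\subset A_j$ let
$\tilde\pi_X(\theta_X|\phi)=\int\pi_X(\theta_X-u,\phi_{X^c})\rho(u)\,du$. Let
$\cA$ be sparse, with union $Y$. As no bond meets two members of $\cA$, we have the
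following two facts, which also hold for the second replica.
\begin{itemize}
\item Given $\phi_{Y^c}$, the pairs $(\phi_X,\xi_X)$, $X\in\cA$, are independent
with densities $\pi_X\rho$. In particular the $\theta_X$ are independent with
densities $\tilde\pi_X(\cdot|\phi)$.
\item Given $\theta$ and $\xi_{Y^c}$, the $\xi_X$ are independent with densities
$\rho(\xi_X)\,\pi_X(\phi)/\tilde\pi_X(\theta_X|\phi)$.
\end{itemize}
An open bond $X$ is of at least one of four types:
\begin{enumerate}
\item $\pi_X(\phi)>M$;
\item $\pi_X(\phi')>M$;
\item $\tilde\pi_X(\theta_X|\phi')<1/M$;
\item $X$ is open and is of none of the types 1--3.
\end{enumerate}
If all bonds of $\cB$ are open, then some $\cA\subset\cB$ of size
$\lceil|\cB|/4\rceil$ consists of bonds of one type. For a given $\cA$, types 1 and
2 each have probability $\nu_j(\pi_X>M\text{ for all }X\in\cA)$. By the first fact,
type 3 has probability at most $M^{-|\cA|}\le\varepsilon_0^{|\cA|}$.

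For type 4, first integrate over $\xi'_Y$, given $\theta,\xi,\xi'_{Y^c}$. By the
second fact, each $\xi'_X$ has density at most $M^2\rho$ on the set where types 2
and 3 fail. Next integrate over $(\phi_Y,\xi_Y)$, given $\phi_{Y^c}$. By the first
fact, each $(\phi_X,\xi_X)$ has density at most $M\rho$ on the set where type 1
fails. The map $(\phi_X,\xi_X)\mapsto(\theta_X,\xi_X)$ preserves
$\lambda^X\otimes\rho$. So type 4 has probability at most
$\prod_{X\in\cA}M^3\epsilon_X(\delta)\le\varepsilon_0^{|\cA|}$.

The four bounds add up to at most $2\nu_j[\Psi_\cA]$.
\end{proof}

\subsubsection{The spin-wave}

Fix $j$ and write $r=r_j$. Let $\tau_\inn=1$ and $\tau_\out=0$. On $A_j$ let
$\tau_x=1$ for $|x|\le2r$, let $\tau_x=0$ for $|x|\ge Kr/2$, and let $\tau_x$ be
affine in $\log|x|$ in between.

A \emph{chain} $\gamma$ of length $\ell=\ell(\gamma)$ is a sequence of $\ell$
distinct bonds contained in $A_j$, in which consecutive bonds intersect. Let
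$x_\gamma$ be a fixed site of its first bond. The chain is \emph{long} if
$\ell R\ge r/2$, and \emph{short} otherwise. In the rest of this proof $C$ denotes
constants depending only on the family of bonds.

Suppose that no long chain is open. Bonds containing $\inn$ stay within
$|x|\le r+2R$, and bonds containing $\out$ stay within $|x|>Kr-R$. Since $r\ge4R$
and $K\ge8$, it follows that $\inn$ is not connected to $\out$, that $\tau=1$ on
the cluster of $\inn$, and that $\tau=0$ on the cluster of $\out$. Two sites of any
other cluster are joined by an open short chain $\gamma$, and for such sites
\[
|\tau_x-\tau_y|\le\frac{2\ell R}{|x_\gamma|\log(K/4)} .
\]
The system has at most $(3Kr)^2$ sites. Squaring the bound of Proposition
\ref{Pone} therefore gives
\begin{equation}\label{chains}
\|q_j-1\|_1^2\le C\delta^{-2}\sum_\gamma a(\gamma)\,\Pb_j(\gamma\text{ is open}),
\end{equation}
where $a(\gamma)=(Kr)^4$ for long chains and
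$a(\gamma)=\ell^2(|x_\gamma|\log K)^{-2}$ for short ones.

\subsubsection{End of the proof}

Every chain of length $\ell$ contains a sparse family of $\lceil\ell/D\rceil$
bonds. By Lemma \ref{Lrare}, $\Pb_j(\gamma\text{ is open})$ is at most twice a sum
of at most $2^\ell$ terms $\nu_j[\Psi_\cA]$, each with $|\cA|\ge\ell/(4D)$. Insert
this in (\ref{chains}), multiply over $j$ and expand the product.

For $X\subset A_j$ the function $\pi_X$ is rotation invariant, so it is a function
of $\omega$ and $\zeta_j$. A union of sparse families $\cA_j$ lying in different
annuli is sparse. Conditional independence and tightness thus give
\[
\E\prod_j\nu_j[\Psi_{\cA_j}]=\mu\Bigl[\prod_j\Psi_{\cA_j}\Bigr]
\le\prod_j(2\varepsilon_0)^{|\cA_j|}.
\]
By (\ref{eps}), the total weight which a chain of length $\ell$ receives is at most
\begin{equation}\label{weight}
2\cdot2^\ell(2\varepsilon_0)^{\ell/(4D)}=2(2D)^{-\ell}.
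\end{equation}
At most $D^\ell$ chains of length $\ell$ start from a given bond, and
$\sum_{x\in A_j}|x|^{-2}\le C\log K$. Hence
\[
\E\prod_{j<m}\|q_j-1\|_1^2\le\prod_{j<m}\frac C{\delta^2}
\Bigl(\frac1{\log K}+(Kr_j)^6\,2^{-r_j/(2R)}\Bigr).
\]
Choose $K$, and then $r_*$, so large that every factor is at most $1/4$. Then
(\ref{prod}) is at most $2^{1-m}$. Since $K^{m+1}>n/(r_*k)$, this proves
(\ref{main}) with $c=\log2/\log K$. \rule{0.5em}{0.5em}

\subsection{Proof of Theorem \ref{T1}}

In case (i) the densities $\pi_X$ are uniformly bounded, so Theorem \ref{Tcrit}
applies. To prove (\ref{ratio}), let $\mu$ be the Gibbs distribution in $\Lambda_n$
with boundary condition $\bar\phi$. Then
\[
p_n(a|\bar\phi)=\mu[\pi_V(a,\phi_{V^c})],\qquad
p_n(ga|\bar\phi)=\mu[\pi_V(a,g^{-1}\phi_{V^c})].
\]
The function $\pi_V$ is local, and is bounded above and away from zero by constants
depending on $V$. So (\ref{ratio}) follows from (\ref{main}).

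In case (ii) put $w=e^{-U}$. Taking equal $b_i$ in (\ref{adm}) shows that
$w(\cdot,b)\in L^4$. As $w(a,gb)=w(g^{-1}a,b)$, the map $b\mapsto w(\cdot,b)$ is
continuous from $S$ to $L^4$, with constant norm. For an edge $X$ with neighbouring
spins $b_1,\dots,b_6$, the density $\pi_X$ is proportional to
\[
(a,a')\mapsto w(a,a')\prod_{i=1}^3w(a,b_i)\prod_{i=4}^6w(a',b_i).
\]
The two triple products depend continuously on the $b_i$ in $L^{4/3}(S)$, and
$w\in L^4(S^2)$. By H\"older's inequality the whole function depends continuously
on the $b_i$ in $L^1(S^2)$. Its integral is positive: by (\ref{adm}), the integral
over $a'$ is positive for every $a$, and the first triple product is not almost
everywhere zero.

Since $S^6$ is compact, the densities $\pi_X$ form a compact, hence uniformly
integrable, subset of $L^1$. So for some $M$ the conditional probability of
$\{\pi_X>M\}$ given $\phi_{X^c}$ is always at most $\varepsilon_0$. The members of
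a sparse family are conditionally independent given the other spins. This gives
tightness, and Theorem \ref{Tcrit} applies. \rule{0.5em}{0.5em}

\subsection{Hard-core case: Proof of Theorem \ref{Thard}}

Add a constant to $U$ so that $w=e^{-U}\le1$. Let $Z$ be the partition function of
a finite volume, and $Z_{-E}$ the partition function with the edges of $E$ deleted.
In cases (a) and (c) we show that
\begin{equation}\label{ruelle}
Z_{-E}\le\kappa^{|E|}Z,
\end{equation}
with $\kappa\ge1$ depending only on the model. This implies tightness. Indeed,
$\pi_X>M$ forces $z_X<1/M$. If $\cA$ is sparse and $E$ consists of the $7|\cA|$
edges meeting its members, then integration over the spins of $\cA$ gives
\begin{equation}\label{tight}
\mu(\pi_X>M\text{ for all }X\in\cA)\le M^{-|\cA|}Z_{-E}/Z .
\end{equation}
We then take $M=\kappa^7/\varepsilon_0$ and apply Theorem \ref{Tcrit}.

\subsubsection{The torus}

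We use the chessboard estimate \cite{FILS}, \cite[Chapter 10]{FV} for the product
measure on $\T=\T_L$, which is reflection positive across lattice lines. A similar
use is made of it in \cite{MP}. It states that, for bounded functions $f_P\ge0$ of
the four spins of the unit squares $P$,
\[
\int\prod_Pf_P\le\prod_P\Bigl(\int\prod_{P'}f_{P\to P'}\Bigr)^{1/|\T|},
\]
where $f_{P\to P'}$ is $f_P$ carried to $P'$ by successive reflections. Give the
edges symmetric weights $w_e\le1$, and take $f_P=\prod_{e\subset P}w_e^{1/2}$. The
partition function with these weights then satisfies
\begin{equation}\label{chess}
Z\bigl((w_e)\bigr)\le\prod_PZ_P^{1/|\T|},
\end{equation}
where $Z_P$ has the four weights of $P$ repeated over the torus by reflections.

Let $w_e=1$ on $E$ and $w_e=w$ elsewhere. Then $Z_P\le1$ for the at most $2|E|$
squares with an edge in $E$, and $Z_P=Z\le1$ for the others. So
$Z_{-E}\le Z^{1-2|E|/|\T|}$. Next apply the chessboard estimate with
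$f_P=\prod_{e\subset P}w^{1/2}$ for one square and $f_P=1$ for the others. It gives
$Z^{1/|\T|}\ge\operatorname{tr}T^4>0$, where $T$ is the nonzero self-adjoint
operator with kernel $w^{1/2}$. This proves (\ref{ruelle}) with
$\kappa=(\operatorname{tr}T^4)^{-2}$, and hence (a).

\subsubsection{Equilibrium states}

We pass from the torus to infinite volume by a large deviation argument, in the
spirit of \cite{BK}. Keep $\kappa$ and $M$ as above. Up to isolated sites, the
graph $\Lambda_n$ is obtained from $\T_{n+1}$ by deleting $O(n)$ edges, and
deleting edges does not decrease partition functions. So (\ref{ruelle}) for the
torus and (\ref{tight}) give, for sparse $\cB$ in $\Lambda_{n-1}$,
\[
\mu_n^{\rm f}(\pi_X>M\text{ for all }X\in\cB)\le e^{O(n)}\varepsilon_0^{|\cB|}.
\]
Let $\mu$ be an equilibrium state. Fix a finite sparse $\cA$, and let $\mathcal D$
be the event that $\pi_X>M$ for all $X\in\cA$. For large $n$ there are $N\ge c(\cA)n^2$
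disjoint translates of $\cA$ in $\Lambda_{n-1}$ whose union is sparse. Let $\Sigma$
count the corresponding translates of $\mathcal D$ which occur. For $s>0$, write
$e^{s\one_{\mathcal D}}=1+(e^s-1)\one_{\mathcal D}$ and expand the product to get
\[
\log\mu_n^{\rm f}[e^{s\Sigma}]\le O(n)+N(e^s-1)\varepsilon_0^{|\cA|}.
\]
By the entropy inequality,
$sN\mu(\mathcal D)=\mu[s\Sigma]\le o(n^2)+\log\mu_n^{\rm f}[e^{s\Sigma}]$. Divide
by $sN$, let $n\to\infty$, and then let $s\to0$. We obtain
$\mu(\mathcal D)\le\varepsilon_0^{|\cA|}$, which proves (b).

\subsubsection{Monotone interactions}

For a constant boundary condition, merge the boundary into one site. By symmetry,
integrating over its spin does not change the partition functions. It is therefore
enough to prove, on any finite multigraph, that
$Z\ge Z_{-\{e\}}\iint w\,d\lambda\,d\lambda$ for every edge $e=\{x,y\}$. Iteration
then gives (\ref{ruelle}).

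Let $Y(a,b)$ be the partition function without $e$ and with $\phi_x=a$,
$\phi_y=b$. It depends only on $a\cdot b$. It is non-decreasing in $a\cdot b$; this
is the monotonicity of densities of Cohen-Alloro and Peled \cite{CP}, and we
include a proof.

Let $a\cdot b>a'\cdot b$, and let $\sigma$ be the reflection exchanging $a$ and
$a'$. Then $a$ and $b$ lie in the same open hemisphere bounded by the mirror of
$\sigma$. Write each spin as $\hat\phi_z$ or $\sigma\hat\phi_z$, with $\hat\phi_z$
in that hemisphere, and set $\epsilon_z=1$ or $-1$ accordingly. Given $\hat\phi$,
monotonicity of $w$ shows that each edge weight has the form
$u+u'\epsilon_z\epsilon_{z'}$ with $u,u'\ge0$. The difference $Y(a,b)-Y(a',b)$ is
an integral over $\hat\phi$ of
$\sum_{\epsilon:\epsilon_y=1}\epsilon_x\prod(u+u'\epsilon_z\epsilon_{z'})$. Every
monomial in the expansion of this expression has a nonnegative sum, so
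$Y(a,b)\ge Y(a',b)$.

Both $Y$ and $w$ are thus non-decreasing in $a\cdot b$. Chebyshev's association
inequality gives $Z=\iint Yw\ge\iint Y\iint w$, which proves (c).
\rule{0.5em}{0.5em}

\subsection{Long-range case: Proof of Theorem \ref{Tlong}}

Let $\mu$ be a Gibbs state and $u=\|U\|_\infty$. The finite marginals of $\mu$ have
bounded densities. So, by (\ref{cont}), $t\mapsto\mu[f(\phi+t)]$ is continuous for
bounded local $f$. Considering its Fourier coefficients, we see that it is enough
to prove $\mu[f]=0$ when $|f|\le1$, $f$ depends on a finite set $V$, and
$f(\phi+t)=e^{ikt}f(\phi)$ for some integer $k\ne0$.

Fix a large $n$ and a boundary condition $\bar\phi$. Put
$h_x=\sum_{y\notin\Lambda_n}J_{x-y}U(\phi_x,\bar\phi_y)$. For $0\le a\le1$ consider
the system on $\Lambda_n$ with the pair weights $e^{-J_{x-y}U}$ and the one-site
weights $e^{-ah_x}$. For $a=1$ it is the Gibbs distribution, and for $a=0$ it is
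invariant. We write $\langle\cdot\rangle^a$ and $F^a_x$ for the objects of Section
\ref{Snoise}. \emph{The field $\theta$ always has the law given by $a=1$.} Under
$\Pb^a$ the two replicas are drawn from $\langle\cdot\rangle^a$.

\subsubsection{The clusters}

For a pair bond, $\eta_{\{x,y\}}\le|J_{x-y}|\,O_{xy}$, where
\[
O_{xy}=\bigl|U(\phi_x,\phi_y)+U(\phi'_x,\phi'_y)-U(\phi'_x,\phi_y)
-U(\phi_x,\phi'_y)\bigr|\le4u .
\]
By (\ref{cont}), the mean $\epsilon(\delta)$ of $O_{xy}$ under the product law
$\lambda\otimes\rho\otimes\rho$ of $(\theta,\xi,\xi')$ tends to $0$ with $\delta$.

The terms of the Hamiltonian involving a set $Y$ total at most $u|Y|$ in absolute
value. So the density of $\theta_Y$, and the conditional densities of $\xi_Y$ and
$\xi'_Y$ relative to $\rho$, are each at most $e^{2u|Y|}$. Along a self-avoiding
path $x_0,\dots,x_\ell$, alternate steps are disjoint. The path is therefore open
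with $\Pb^a$-probability at most
\[
e^{6u(\ell+1)}(4u)^{\lfloor\ell/2\rfloor}\epsilon(\delta)^{\lceil\ell/2\rceil}
\prod_i|J_{x_i-x_{i-1}}|\le2^{-\ell}\prod_i|J_{x_i-x_{i-1}}|,
\]
once $\delta$ is fixed small enough. Consequently
\begin{equation}\label{d}
\Pb^a(x\lr y)\le d(x-y),\qquad d=\sum_{\ell\ge0}2^{-\ell}|J|^{*\ell},\qquad
\sum_xd(x)=2 .
\end{equation}

Now $\frac d{da}\langle f\rangle^a=-\sum_y\langle f;h_y\rangle^a$. Also
$\|h_y\|_\infty\le u\sum_{z\notin\Lambda_n}|J_{y-z}|$, which is at most $u$ and
tends to $0$ for each $y$ as $n\to\infty$. Lemma \ref{Lcov} and (\ref{d}), applied
to $f$ and to $s_x$, give
\begin{equation}\label{free}
\E|\langle f\rangle^1-\langle f\rangle^0|=o(1),\qquad\E|F_x^1-F_x^0|=o(1)
\end{equation}
for each fixed $x$. Here and below $o(1)$ refers to $n\to\infty$ and is uniform in
$\bar\phi$.

\subsubsection{The spin-wave}

Let $\tau$ be finitely supported and equal to $1$ on $V$. Put
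$\cE_d=\sum_{x,y}d(x-y)(\tau_x-\tau_y)^2$, and define $\cE_{|J|}$ likewise.

Consider the matrix $N_{xy}=\E[F_x^0F_y^1]$. By (\ref{ibp}) and (\ref{der}),
$N_{xy}=-\E\langle s_x;s_y\rangle^0$ for $x\ne y$. So $N$ is symmetric, and
$|N_{xy}|\le2\delta^{-2}d(x-y)$ off the diagonal. Its row sums vanish, by
(\ref{ibp}) in the direction $\one$, because $F_x^0(\theta+t\one)=F_x^0(\theta)$.
As in Lemma \ref{Lfisher}, and using (\ref{free}),
\[
\E(F_\tau^1)^2=\E[F^0_\tau F^1_\tau]+o(1)\le\delta^{-2}\cE_d+o(1).
\]
By (\ref{ward}) for $a=0$,
\[
ik\langle f\rangle^0=\partial_\tau\langle f\rangle^0+
\sum_y(1-\tau_y)\langle f;s_y\rangle^0 .
\]
Take expectations. By (\ref{ibp}), the first term on the right contributes at most
$\delta^{-1}\cE_d^{1/2}+o(1)$. By Lemma \ref{Lcov} and the Cauchy--Schwarz
inequality, the second contributes at most
\[
2\delta^{-1}\sum_{x\in V}\sum_y|\tau_x-\tau_y|\,d(x-y)\le
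2\delta^{-1}|V|(2\cE_d)^{1/2}.
\]
Use (\ref{free}) again, average $\bar\phi$ over $\mu$, and let $n\to\infty$. We
find $|\mu[f]|\le4\delta^{-1}|V|\,\cE_d^{1/2}$.

The Cauchy--Schwarz inequality along paths gives
$\cE_d\le\sum_\ell\ell^22^{-\ell}\cE_{|J|}=6\,\cE_{|J|}$. By the Dirichlet
principle, recurrence allows us to choose $\tau$ with $\cE_{|J|}$ arbitrarily
small. Hence $\mu[f]=0$. \rule{0.5em}{0.5em}

\subsection{Delocalization: Proof of Theorem \ref{Tsurf}}

Normalize $w=e^{-U}\le1$ and write $\T=\T_L$. Partition functions are now integrals
with one pinned site, and they do not depend on which site is pinned.

\subsubsection{Tightness}

Inequality (\ref{chess}) remains true for even integrable weights $w_e\le1$. For
compactly supported weights, apply it to spins on a circle of length $\ell$. If
$\ell$ is large, configurations lift to $\R$, each partition function is $\ell$
times the pinned one, and the factors $\ell$ cancel. Monotone convergence gives the
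general case.

We need two elementary bounds. First, a partition function is at most
$\prod\int w_e$, the product being over any spanning tree. Second,
$Z\ge\kappa^{|\T|}$ for some $\kappa=\kappa(U)\in(0,1]$. Indeed, by the Lebesgue
density theorem there are $c>0$ and an interval $I$ on which $w\ge c$ outside a set
of measure $|I|/100$. Confine the even sites to $[0,|I|/100]$. The integral over
each odd site is then at least $c^4|I|/2$.

Call an edge $X$ \emph{steep} if one of the seven edges meeting it has a gradient
exceeding $B$ in absolute value. Call it \emph{jammed} if it is not steep and
$z_X<1/M$, and \emph{bad} if it is steep or jammed. If $X$ is not bad, then
$\pi_X\le M$. Put $b=\max(1,\int w)$ and $t_B=\int_{|a|>B}w$.

Let $E$ be a set of edges, and use (\ref{chess}) with the weight $w\one_{|a|>B}$ on
$E$. At least $|E|/2$ squares have an edge in $E$. For each of them, $Z_P$ carries
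this weight on a matching of $|\T|/4$ edges, which extends to a spanning tree. So,
for large $B$,
\[
\Pb(\text{all gradients on }E\text{ exceed }B)\le(t_B^{1/4}b/\kappa)^{|E|/2}.
\]

Next let $\cA$ be sparse, let $E$ be the set of edges meeting its members, and pin
a site outside $\cA$. If some value of $\phi_X$ is not steep, then on a unit square
of values all seven gradients are at most $B+1$. Let $Z'$ have the weight
$\one_{[-B-1,B+1]}$ on $E$. Integration over the spins of $\cA$ and (\ref{chess})
give
\[
\Pb(\text{all }X\in\cA\text{ are jammed})\le M^{-|\cA|}Z'/Z\le
M^{-|\cA|}\bigl((b+2B+2)/\kappa\bigr)^{14|\cA|}.
\]

If all members of $\cA$ are bad, then at least half of them are steep or at least
half are jammed. There are at most $14^{|\cA|}$ ways to choose such a subfamily
and, in the first case, an offending edge for each of its members. Choosing $B$ and
then $M$ large, we conclude that
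\begin{equation}\label{bad}
\Pb(\text{all }X\in\cA\text{ are bad})\le\varepsilon_0^{|\cA|}.
\end{equation}

\subsubsection{The clusters and the spin-wave}

Regard $\phi$ and $\theta=\phi+\xi$ as elements of $\R^\T/\R\one$, with Lebesgue
measure as the reference measure, while $\xi\in\R^\T$. Formulas
(\ref{der})--(\ref{ward}) and Lemmas \ref{Lcov} and \ref{Lfisher} hold with the
same proofs.

We adapt Lemma \ref{Lrare}. Represent $\theta$ by setting it to zero at a site
outside $Y$. The two facts about conditional laws then hold as stated. The four
types are now: (1) $X$ is bad for $\phi$; (2) $X$ is bad for $\phi'$; (3) $X$ is
not bad for $\phi'$ and $\tilde\pi_X(\theta_X|\phi')<1/M'$; (4) $X$ is open and of
none of these types. Types 1 and 2 are controlled by (\ref{bad}).

Given the spins outside $X$, the values of $\phi'_X$ which are not steep lie in a
square of side $2B$. For type 3, either a coordinate of $\xi'_X$ exceeds $1$ in
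absolute value, or $\theta_X$ falls in a square of side $2B+2$ at a point where its
density is below $1/M'$. So type 3 costs a factor $2e^{-1/\delta}+(2B+2)^2/M'$ per
bond.

For type 4, the two integrations in Lemma \ref{Lrare} give a factor
$2BM^2M'\int_{-B}^B\bar\eta(a)\,da$ per bond. Here $\bar\eta(a)$ is the mean of
$\eta_X$ over independent $\xi_X,\xi'_X\sim\rho$ when the gradient of $\phi$ on $X$
equals $a$. The integral tends to $0$ with $\delta$, as before, since translation
is continuous in $L^1_{\rm loc}(\R)$.

Choose $M'$ and then $\delta$ so that both factors are at most $\varepsilon_0$. As
in (\ref{weight}), a chain of $\ell$ edges is open with probability at most
$2(2D)^{-\ell}$. Hence $\Pb(x\lr y)\le C2^{-|x-y|}$.

For $v\ne0$ take $\tau_x=\min\{1,\log(1+|x|)/\log(1+|v|)\}$. Then
$\tau_x-\tau_y=0$ if $|x|,|y|\ge|v|$, and always
\[
|\tau_x-\tau_y|\le\frac{|x-y|}{(1+\min(|x|,|y|))\log(1+|v|)} .
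\]
Therefore $\cE(\tau)\le C/\log(1+|v|)$. Let $h$ be a $\mathcal C^1$ function with
$0\le h\le5$ and $\one_{[a-1,a+2]}\le h'\le1$. Since $\tau_v-\tau_0=1$, formula
(\ref{ibp}) with $\Phi=h(\theta_v-\theta_0)$ and Lemma \ref{Lfisher} give
\[
\Pb\bigl(\theta_v-\theta_0\in[a-1,a+2]\bigr)\le5\delta^{-1}\cE(\tau)^{1/2}.
\]
The left side is at least
$\Pb(a\le\phi_v-\phi_0\le a+1)\,\Pb(|\xi_v-\xi_0|\le1)$, and the last factor is a
positive constant. This proves the first assertion. It follows that every interval
of length $c\sqrt{\log|v|}\ge1$ has probability at most $1/2$, for small $c$. This
gives the variance bound. \rule{0.5em}{0.5em}

\subsection{Symmetry breaking: Proof of Proposition \ref{Pex}}

Let $\lambda$ be the product of the Haar measure and a probability measure on $\Z$
with full support, and let $\epsilon_k=2^{-|k|}/10$. Consider the following Markov
kernel on $S$. From $(\alpha,k)$, with probability $1-\epsilon_k$, go to
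$(\alpha+u_k,k+1)$, where $u_k$ is uniform on $[-\epsilon_k,\epsilon_k]$. With
probability $\epsilon_k$, \emph{restart} at a point drawn from $\lambda$.

The density $w(s,t)$ of this kernel is positive, rotation invariant, and bounded in
$s$ for each $t$. So all the multi-step transition densities are positive and
finite. Put $U=-\log w$ on the horizontal edges, oriented to the right, and $U=0$
on the vertical ones. Each $z_V$ is a product of such densities. Independent rows,
each a Markov chain indexed by $\Z$ with kernel $w$, form a Gibbs state.

To construct such a chain, take independent $u_k$ and independent events of
probabilities $\epsilon_k$, $k\in\Z$. Let $k_*\in\Z\cup\{+\infty\}$ be the first
index whose event occurs; it exists by the Borel--Cantelli lemma. Set
$\phi_x=(\sum_{k<x}u_k,\,x)$ for $x\le k_*$. Restart at time $k_*+1$, and follow
the kernel afterwards. Since $\sum_k\epsilon_k=0.3$, the angle of $\phi_0$ lies in
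$[-0.3,0.3]$ with probability at least $0.7$. In an invariant state this
probability would be $0.3/\pi$. \rule{0.5em}{0.5em}

\end{document}
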